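\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath}
\usepackage[linktocpage=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\zz}{{\mathbb Z}}
\newcommand{\qqq}{{\mathbb Q}}
\newcommand{\rr}{{\mathbb R}}
\newcommand{\cc}{{\mathbb C}}
\newcommand{\pp}{{\mathbb P}}
\newcommand{\sh}{\mathcal}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}

\begin{document}

\title{The real numbers which are Seshadri constants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the set of Seshadri constants in every dimension. A positive real number $\eps$ is the Seshadri constant of an ample line bundle at a point of a smooth complex projective $n$-fold if and only if $\eps^n$ is an integer or $\eps^k$ is rational for some $1\leq k<n$. We prove the corresponding statement for any number of points. We also construct, in every dimension and every degree, polarized manifolds whose Seshadri constants at $r$ very general points are maximal for all $r\geq 1$.
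\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Let $X$ be a complex projective variety of dimension $n$, let $L$ be an ample line bundle on $X$, and let $p_1,\dots,p_r$ be distinct points. The \emph{Seshadri constant} of $L$ at these points is
\begin{equation}\label{definition}
\eps(L;p_1,\dots,p_r)=\inf_C \frac{(L\cdot C)}{\sum_{j=1}^r \mult_{p_j}C},
\end{equation}
where $C$ runs over the integral curves through at least one of the points. If the points are smooth and $E$ is the exceptional divisor of their blowup, this is the largest $\eps$ for which $L-\eps E$ is nef. Hence $\eps\leq (L^n/r)^{1/n}$, and the Seshadri constant is called \emph{maximal} when equality holds.

We will be concerned with the problem of which numbers arise in this way when $X$ is smooth. There is one classical restriction. Since $L-\eps E$ is nef but not ample, the Nakai criterion for real divisors of Campana and Peternell \cite{CP90} provides a subvariety of some dimension $k\geq 1$ on which $(L-\eps E)^k$ vanishes. It does not lie in $E$, where $L-\eps E$ is ample, so its image $V\subseteq X$ satisfies
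\begin{equation}\label{CP}
\eps^k=\frac{(L^k\cdot V)}{\sum_{j=1}^r\mult_{p_j}V}.
\end{equation}
If $k=n$, then the denominator is $r$.

Consider first the case of one point. Every positive rational number occurs on a surface, by a construction which goes back to Miranda, see \cite[\S5.2]{La04} and \cite{BS11}. Whether any irrational number occurs was open for a long time \cite[Remark 5.1.13]{La04}. Laface and Ugaglia \cite{LU26} recently obtained the value $2\sqrt5$ on a rational surface, and their example was extended to an infinite series in \cite{MMSZ26}. Rollenske \cite{Ro26} has since derived irrational Seshadri constants from minimal valuations. For many points, OpenAI proved Nagata's conjecture \cite{OAI26a} and showed that, on any given polarized manifold, the Seshadri constant at $r$ very general points is maximal once $r$ is large \cite{OAI26b,OAI26c}.

Our main result is that (\ref{CP}) is the only restriction, whatever the dimension and the number of points.

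\begin{thm}\label{main theorem}
Let $n,r\geq 1$ be integers and $\eps$ a positive real number. There exist a smooth complex projective variety $X$ of dimension $n$, an ample line bundle $L$ on $X$ and distinct points $p_1,\dots,p_r\in X$ with $\eps(L;p_1,\dots,p_r)=\eps$ if and only if one of the following holds:

(a) $r\eps^n$ is an integer;

(b) $\eps^k$ is rational for some integer $k$ with $1\leq k\leq n-1$.
\end{thm}

For instance, the one-point Seshadri constants on surfaces are the positive rational numbers and the square roots of positive integers. On threefolds they are the square roots of positive rational numbers and the cube roots of positive integers. In particular, starting in dimension three, irrational one-point Seshadri constants can be arbitrarily small and need not be algebraic integers.

The examples for (a) are weighted hypersurfaces, and one of them serves for all $r$ at once.

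\begin{thm}\label{all r}
Let $n\geq 2$ and $d\geq 1$. Let $a_1,\dots,a_n\geq 9$ be pairwise coprime integers, $N=da_1\cdots a_n$, and $c$ a sufficiently large integer coprime to all $a_i$. If $F$ is a very general weighted form of degree $Nc$, then
$$X=\{y^N=F(x_0,\dots,x_n)\}\subset \pp(1,a_1,\dots,a_n,c)$$
is smooth, $L={\sh O}_X(1)$ is an ample line bundle with $L^n=d$, and for every $r\geq1$ the Seshadri constant of $L$ at $r$ very general points is $(d/r)^{1/n}$.
\end{thm}

The proofs use three known ideas. The first is the degeneration along the two branches of a nodal curve from \cite{OAI26b,OAI26c}, which builds on \cite{CFK17} and for which we follow Ito's account \cite{It26}. Its consequences for weighted blowups are discussed in \cite{Te26} and \cite[Appendix C]{It26}. The second is the passage from monomial valuations to Seshadri constants by means of cyclic covers, as in the work of K\"uronya and Rollenske on covers of the plane \cite{KR}; see also \cite{Ro26}. The third is Miranda's device of making a singular variety a fiber of a pencil. We prove below all that we need from these sources.

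The difficulty in combining them is that the degeneration applies only when the relevant weights are far apart, which for covers of $\pp^n$ forces $L^n$ to be large. We therefore cover a weighted projective space of very small volume, in such a way that ${\sh O}(1)$ becomes a line bundle upstairs. To obtain denominators, we let the branch divisor agree with a multiple of a smooth germ to high order. This raises the degree of the cover and creates isolated hypersurface singularities, but it does not change the Seshadri constant.

The choices involved are very general, so we make no claim over countable fields. Nor do we determine the possible values of the global constant $\inf_{p}\eps(L;p)$.

\section{Orders of vanishing of Laurent polynomials}

This section contains the interpolation statement on which the construction rests, Corollary \ref{flexible}. For $b\in\rr_{>0}^n$, let
$$\Delta(b)=\Big\{u\in\rr_{\geq0}^n:\ \sum_i u_i/b_i\leq 1\Big\}.$$
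Given holomorphic coordinates $z_1,\dots,z_n$ centered at a point and a nonzero germ $f$ there, we write $\ord_b f$ for the minimum of $\sum u_i/b_i$ over the monomials $z^u$ which appear in $f$. For a compact convex set $P\subset\rr^n$ and a real number $k\geq0$, let $V_k(P)$ be the space of Laurent polynomials with exponents in $kP$. Note that $V_k(\Delta(b))$ is a space of polynomials preserved by all translations of $\cc^n$.

By a \emph{system} on a connected complex $n$-manifold we mean a family $W=(W_k)$ of finite dimensional spaces of holomorphic functions, indexed by a subset of $\rr_{\geq0}$, with only countably many distinct members.

\begin{defn}
A system $W$ \emph{admits} $(b,r)$ if there are $r$ distinct points, with coordinates centered at each of them, such that for all $k$, every nonzero $f\in W_k$ satisfies $\ord_bf\leq k$ at one of the points at least. We say that $P$ admits $(b,r)$ if the system $(V_k(P))_{k\geq0}$ on $(\cc^*)^n$ does. When $r=1$, we omit it from the notation.
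\end{defn}

The next lemma is a form of the usual degeneration to initial terms, cf. \cite{It13}. For $\omega\in\rr^n_{>0}$, we denote by $v_\omega(f)$ the least $\omega$-weight of a monomial of $f$, and by $\mathrm{in}_\omega f$ the sum of the terms of that weight.

\begin{lem}\label{degeneration}
Let $U\subset\cc^n$ be a polydisc centered at the origin, and $W$ a system on $U\cap(\cc^*)^n$ whose elements are products of Laurent monomials and holomorphic functions on $U$. Assume that there is $\omega\in\rr^n_{>0}$ such that $\mathrm{in}_\omega f\in V_k(P)$ for all $k$ and all nonzero $f\in W_k$. If $P$ admits $(b,r)$, then so does $W$.
\end{lem}

\begin{proof}
Fix points $o_1,\dots,o_r\in(\cc^*)^n$ and coordinates at them which show that $P$ admits $(b,r)$. Let $J_{k,j}\subset{\sh O}_{o_j}$ be the ideal of germs with $\ord_b>k$, which has finite codimension. The set $\Lambda$ of all $\lambda\in(\cc^*)^n$ with $\lambda o_1,\dots,\lambda o_r\in U$ is a product of punctured discs. The linear maps
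$$e_k(\lambda):W_k\longrightarrow\bigoplus_{j=1}^r{\sh O}_{o_j}/J_{k,j},\qquad f(z)\longmapsto f(\lambda z),$$
depend holomorphically on $\lambda\in\Lambda$.

Fix $k$ and choose a basis $f_1,f_2,\dots$ of $W_k$ adapted to the filtration by $v_\omega$, so that the $\mathrm{in}_\omega f_i$ are linearly independent. They belong to $V_k(P)$, so their images in the target of $e_k$ are independent too. Let $\lambda(s)=(s^{\omega_1},\dots,s^{\omega_n})$ for real $s>0$. As $s\to0$,
$$s^{-v_\omega(f_i)}f_i(\lambda(s)z)\longrightarrow \mathrm{in}_\omega f_i$$
uniformly on compact subsets of $(\cc^*)^n$. Thus $e_k(\lambda(s))$ is injective for small $s$, and $e_k(\lambda)$ is injective outside a proper analytic subset of $\Lambda$.

Only countably many distinct spaces $W_k$ and ideals $J_{k,j}$ occur. By Baire's theorem, some $\lambda$ makes all the $e_k(\lambda)$ injective. The points $\lambda o_j$, with the coordinates transported by $\lambda$, are as required.
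\end{proof}

Taking $\omega_i=1/b_i$, we obtain the following \emph{transitivity} property: if $W$ admits $b$ and $\Delta(b)$ admits $(b',r)$, then $W$ admits $(b',r)$.

\begin{lem}\label{splitting}
The simplex $\Delta(b_1,\dots,b_{n-1},rb_n)$ admits $(b,r)$.
\end{lem}

\begin{proof}
We use the points $(1,\dots,1,j)$ for $1\leq j\leq r$, with the translated standard coordinates. Expand a nonzero element of $V_k$ as $\sum_u f_u(x_n)\prod_{i<n}(x_i-1)^{u_i}$. Choose $u$ with $f_u\neq0$ and let $k'=k-\sum_{i<n}u_i/b_i$. Since $\deg f_u\leq rb_nk'$, the polynomial $f_u$ vanishes to order at most $b_nk'$ at one of $1,\dots,r$.
\end{proof}

The following is the nodal degeneration of \cite{OAI26b,OAI26c}, in the form in which we need it; compare \cite[Proposition 8.1]{It26}.

\begin{prop}\label{move}
If $0<w\leq\frac13\min\{A,B\}$, then $\Delta(A,B,b_3,\dots,b_n)$ admits $(w,AB/w,b_3,\dots,b_n)$.
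\end{prop}

\begin{proof}
It is enough to treat $n=2$. Indeed, in general we may expand in powers of $x_3-1,\dots,x_n-1$ and apply the planar statement to one nonzero coefficient, with $k$ replaced by $k-\sum_{i\geq3}u_i/b_i$. Let
$$h=\min\{A/3,B/2\},\qquad \ell=AB/h=\max\{2A,3B\},\qquad w'=AB/w.$$
Then $w'\geq\ell\geq 6h$. Write $w'=Mh+\tau$ with $M\in\zz$ and $0<\tau\leq h$, and let $\sigma=\ell-\tau$, so that $0<\sigma\leq Mh$. Consider the polygons
$$Q=\mathrm{conv}\{(0,0),(\sigma,0),(h,h),(0,\tau)\},\qquad T=\mathrm{conv}\{(-\tau,0),(\sigma,0),(0,h)\}.$$
We will show in turn that $T$, $Q$ and $\Delta(A,B)$ admit $(w,w')$. We use repeatedly that a nonzero Laurent polynomial in one variable, with exponents in an interval of length $t$, vanishes to order at most $t$ at $1$.

\emph{The triangle $T$.} The change of exponents $(i,j)\mapsto(i+Mj,j)$ comes from an automorphism of the torus. It takes $T$ to the triangle $T'$ with vertices $(-\tau,0)$, $(\sigma,0)$ and $(Mh,h)$, whose horizontal width is $w'$. The longest vertical chord of $T'$ lies over $\sigma$ and has length $h\ell/w'=w$. Hence, for $0\leq j\leq kw$, the vertical chords of $kT'$ of length at least $j$ lie over an interval of length $w'(k-j/w)$.

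Let $f=\sum_i x^if_i(y)\in V_k(T')$ be nonzero and let $j$ be the least order of vanishing of an $f_i$ at $y=1$. Then $j\leq kw$. The coefficient of $(y-1)^j$ in $f$ is a nonzero Laurent polynomial in $x$ with exponents in the interval just described. Therefore $f$ contains a monomial $(y-1)^j(x-1)^e$ with $e\leq w'(k-j/w)$, that is, with $j/w+e/w'\leq k$.

\emph{The quadrilateral $Q$.} Since $h/\sigma+h/\tau>1$, the four listed points are the vertices of $Q$, and the segment from $(0,0)$ to $(h,h)$ is a diagonal. It follows that on the slice $i-j=e$ of $kQ$, the coordinate $j$ ranges over an interval whose length is the height of $kT$ over $e$.

Write $f\in V_k(Q)$ as $\sum_e x^ef_e(xy)$, and use the coordinates $x$ and $\theta=xy-1$ on $\{0<|x|,|\theta|<1\}$. By the previous paragraph, the term of lowest order in $\theta$ of each nonzero $x^ef_e(1+\theta)$ has its exponent in $kT$. Only such terms can appear in $\mathrm{in}_{(1,1)}f$, so Lemma \ref{degeneration} applies.

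\emph{The triangle $\Delta(A,B)$.} Let $x,y$ now be the standard coordinates translated so as to be centered at $(1,1)$, with $\deg x=1/A$ and $\deg y=1/B$. Then $V_k(\Delta(A,B))$ consists of the polynomials of degree at most $k$. The irreducible polynomial $g=y^2-x^2(x+1)$ has degree $1/h$, and $g=\xi\eta$ in the local coordinates $\xi,\eta=y\pm x\sqrt{1+x}$. We give these coordinates the weights $\omega=(1/\sigma,1/\tau)$.

Let $f=g^jf_1$ have degree at most $k$, with $f_1$ not divisible by $g$. Then $\deg f_1\leq k'=k-j/h$. The polynomial $f_1(s^2-1,s^3-s)$ is nonzero, and its degree in $s$ is at most $k'\max\{2A,3B\}=k'\ell$. Its orders of vanishing at $s=\pm1$ are the orders $e_1,e_2$ of $f_1$ along the branches $\eta=0$ and $\xi=0$. The monomials $\xi^{e_1}$ and $\eta^{e_2}$ both appear in $f_1$, so
$$v_\omega(f_1)\leq\min\Big\{\frac{e_1}{\sigma},\frac{e_2}{\tau}\Big\}\leq\frac{e_1+e_2}{\sigma+\tau}\leq k'.$$
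The exponents of $\mathrm{in}_\omega f$ thus lie in $(j,j)+k'\Delta(\sigma,\tau)\subseteq kQ$, and Lemma \ref{degeneration} applies once more.
\end{proof}

\begin{cor}\label{flexible}
(a) Let $\alpha,b\in\rr_{>0}^n$ satisfy $\prod\alpha_i=r\prod b_i$. If $3\alpha_i\leq b_j$ for all $i\geq 1$ and $j\geq2$, then $\Delta(\alpha)$ admits $(b,r)$.

(b) If $r\geq3^n$, $e>0$ and $w=er^{-1/n}$, then $\Delta(e,\dots,e)$ admits $((w,\dots,w),r)$.
\end{cor}

\begin{proof}
For $n=1$, both parts are Lemma \ref{splitting}, so assume $n\geq2$.

(a) Let $b'=(b_1,\dots,b_{n-1},rb_n)$. For $j=2,\dots,n$ in turn, replace the first side $A$ and the $j$th side $B=\alpha_j$ of the simplex by $AB/b'_j$ and $b'_j$. As long as $A\leq\alpha_1$, we have $\max\{A,B\}\leq b_j'/3$, hence $AB/b'_j\leq\frac13\min\{A,B\}$. Thus Proposition \ref{move} applies at each step, and the first side keeps decreasing. The product of the sides is preserved, so we end at $b'$. We conclude by transitivity and Lemma \ref{splitting}.

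(b) Here $w\leq e/3$. For $i=1,\dots,n-1$, replace the $i$th side $e$ and the last side $B\geq e$ by $w$ and $eB/w$. We end at $(w,\dots,w,rw)$ and conclude in the same way.
\end{proof}

\section{Cyclic covers of weighted projective spaces}

\subsection{A criterion for maximality}

The results above bound the multiplicities of divisors, whereas (\ref{definition}) concerns curves. At the volume bound, the former control the latter. For one point on a smooth variety this follows from \cite{KL17}; we give a direct argument for the general case.

\begin{lem}\label{criterion}
Let $L$ be an ample line bundle on an integral projective variety $V$ of dimension $n$, let $p_1,\dots,p_r$ be distinct smooth points, and $w=(L^n/r)^{1/n}$. Assume that for all $k\geq1$, every nonzero section of $kL$ has multiplicity at most $kw$ at some $p_j$. Then $\eps(L;p_1,\dots,p_r)=w$.
\end{lem}

\begin{proof}
This is clear if $n=1$. Let $n\geq2$, and suppose that there are $0<t<w$ and an integral curve $C$ with $(L\cdot C)<t\mu$, where $\mu=\sum\mult_{p_j}C$. Let $Y$ be obtained by resolving the singularities of $V$, without changing the smooth locus, and blowing up the $p_j$. Let $E=\sum E_j$ be the divisor over the $p_j$, let $\tilde C\subset Y$ be the strict transform of $C$, and let $\nu:\Gamma\to Y$ be its normalization. Choose a point $q\in\tilde C\cap E$, and a line bundle $M$ of positive degree on $\Gamma$ such that $\nu^*\Omega_Y$ embeds in a direct sum of copies of $M$.

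Let $s$ be a nonzero section of $kL-eE$ with $e\geq tk$, and let $i$ be its multiplicity at a general point of $\tilde C$. It has multiplicity at least $i$ at every point of $\tilde C$, and its Taylor terms of degree $i$ define a nonzero section of $\nu^*(\mathrm{Sym}^i\Omega_Y\otimes{\sh O}_Y(kL-eE))$. Hence
$$i\deg M\geq e\mu-k(L\cdot C)\geq k\big(t\mu-(L\cdot C)\big).$$
So $i\geq\delta k$ for a constant $\delta>0$, which we may take to be at most $t$. In particular, $s|_E$ vanishes to order at least $\delta k$ at $q$.

Filter $\mathrm H^0(V,kL)$ by the subspaces $S_e$ of sections with multiplicity at least $e$ at all the $p_j$. By assumption, $S_e=0$ for $e>kw$. The quotient $S_e/S_{e+1}$ embeds in $\bigoplus_j\mathrm H^0(E_j,{\sh O}(e))$, where $E_j\cong\pp^{n-1}$. For $e\geq tk$, the vanishing at $q$ shows that the image has codimension at least $(\delta k)^{n-1}/(n-1)!$. Therefore
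$$h^0(V,kL)\leq r\binom{\lfloor kw\rfloor+n}{n}-\big((w-t)k-1\big)\frac{(\delta k)^{n-1}}{(n-1)!}.$$
Since $rw^n=L^n$, this contradicts the asymptotic Riemann--Roch theorem.
\end{proof}

\subsection{Covers with prescribed branching}\label{covers}

Fix positive integers $n,r,\rho$ and pairwise coprime integers $a_1,\dots,a_n\geq2$. Let $a=a_1\cdots a_n$. Throughout this subsection we assume that
\begin{equation}\label{standing}
a_i\geq\frac3w\ \text{ for all } i,\qquad\text{where}\quad w=\Big(\frac{\rho}{ra}\Big)^{1/n}.
\end{equation}

Let $\pp=\pp(1,a_1,\dots,a_n)$, with coordinates $x_0,\dots,x_n$. The sheaf ${\sh O}_\pp(a)$ is an ample line bundle. We write its class as $aH$, so that $H^n=1/a$. Setting $x_0=1$ identifies the forms of degree $k$ with $V_k(\Delta(1/a_1,\dots,1/a_n))$. By (\ref{standing}), Corollary \ref{flexible}(a) applies to this simplex and $b=(w/\rho,w,\dots,w)$. We obtain points $o_1,\dots,o_r$ in the chart $x_0=1$, with coordinates $z_1,\dots,z_n$ centered at each of them, such that
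\begin{equation}\label{bound}
\min_j\ (\ord_b f\text{ at }o_j)\leq k\quad\text{for every nonzero form $f$ of degree $k$.}
\end{equation}
These points and coordinates will remain fixed.

\begin{defn}
Let $m\geq1$ and $N=\rho m$. A \emph{cover of type $m$} is a hypersurface
$$V=\{y^N=F(x_0,\dots,x_n)\}\subset\pp(1,a_1,\dots,a_n,c),$$
where $F$ is a form of degree $Nc$ satisfying
\begin{equation}\label{jets}
F(1,x_1,\dots,x_n)\equiv z_1^m\pmod{{\mathfrak m}_{o_j}^{N+1}}\qquad\text{for }j=1,\dots,r.
\end{equation}
The projection $\pi:V\to\pp$ is finite of degree $N$. We denote by $p_j$ the unique point over $o_j$.
\end{defn}

\begin{lem}\label{existence}
Covers of type $m$ exist for all sufficiently large $c$ such that $a\mid Nc$. If moreover $a\mid N$ and $c$ is coprime to $a$, then $V$ can be chosen so that:

$\bullet$ $\cc^*$ acts freely on the punctured affine cone over $V$, so that ${\sh O}_V(1)$ is an ample line bundle of class $\pi^*H$ and of degree $N/a$;

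$\bullet$ $V$ is smooth away from $p_1,\dots,p_r$, and everywhere if $m=1$;

$\bullet$ the divisor $\{x_0=0\}\subset V$ is smooth.
\end{lem}

\begin{proof}
Let ${\sh I}=\prod_j{\mathfrak m}_{o_j}^{N+1}$. For large $c$ with $a\mid Nc$, the sheaf ${\sh I}(Nc)$ is globally generated and has no $\mathrm H^1$. The solutions of (\ref{jets}) then form a nonempty affine space over $\mathrm H^0({\sh I}(Nc))$.

Let $\pp^\circ\subset\pp$ be the complement of the $n$ points at which only one coordinate $x_i$, with $i\geq1$, is nonzero. It is the quotient of an open subset of $\cc^{n+1}$ by a free action of $\cc^*$. A general solution $F$ does not vanish at those $n$ points. By Bertini's theorem, it cuts out smooth divisors, possibly empty, on $\pp^\circ\setminus\{o_1,\dots,o_r\}$ and on $\pp^\circ\cap\{x_0=0\}$.

Now assume that $a\mid N$ and $c$ is coprime to $a$. The weights being pairwise coprime, a nonzero point of $\cc^{n+2}$ with nontrivial stabilizer lies on the $y$-axis or on an $x_i$-axis with $i\geq1$. No such point satisfies $y^N=F$, which proves the first assertion. We may therefore check smoothness on the punctured cone. At a singular point of the cone we have $y=0$ and $F=\mathrm dF=0$. By the choice of $F$ this happens only over the $o_j$, and by (\ref{jets}) it does not happen there if $m=1$. The same argument, applied to $F|_{x_0=0}$, proves the last assertion.
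\end{proof}

The key point is that the Seshadri constant of a cover is independent of its type. Note that (\ref{definition}) makes sense for the ample $\qqq$-Cartier class $\pi^*H$.

\begin{prop}\label{value}
Every cover $V$, of any type $m$, satisfies
$$\eps(\pi^*H;p_1,\dots,p_r)=w.$$
\end{prop}

\begin{proof}
We first show that the left hand side is the same for all covers. It is the infimum of the ratios
\begin{equation}\label{ratio}
\frac{\deg\varphi^*\pi^*H}{\sum_j\sum_{\gamma\in\varphi^{-1}(p_j)}\ord_\gamma(\varphi^{-1}{\mathfrak m}_{p_j})}
\end{equation}
over the nonconstant maps $\varphi:\Gamma\to V$ from smooth connected projective curves whose image contains some $p_j$.

Let $\gamma\in\varphi^{-1}(p_j)$, and let
$$\mu=\min\Big\{\frac{\ord_\gamma z_1}{\rho},\ \ord_\gamma z_2,\ \dots,\ \ord_\gamma z_n\Big\}.$$
This number is positive and finite. All the $z_i$ have order at least $\mu$, so (\ref{jets}) gives
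$$\ord_\gamma(y^N-z_1^m)\geq(N+1)\mu>N\mu.$$
Since $\ord_\gamma z_1^m\geq N\mu$, we get $\ord_\gamma y\geq\mu$, with equality if $\ord_\gamma z_1=\rho\mu$. If instead $\ord_\gamma z_1>\rho\mu$, then one of $z_2,\dots,z_n$ has order $\mu$. As $y,z_1,\dots,z_n$ generate ${\mathfrak m}_{p_j}$, in both cases $\ord_\gamma(\varphi^{-1}{\mathfrak m}_{p_j})=\mu$.

Because $p_j$ is the only point over $o_j$, it follows that (\ref{ratio}) depends only on the map $\pi\circ\varphi:\Gamma\to\pp$. It is unchanged when $\Gamma$ is replaced by a finite cover, and after such a replacement any map to $\pp$ lifts to any given $V$. Hence the infimum does not depend on $V$ or on $m$.

By Lemma \ref{existence}, we may thus assume that $m=1$ and $N=\rho$. Then $F$ has a simple factor, so $V$ is integral. It is smooth at $p_j$, with coordinates $y,z_2,\dots,z_n$, in which the leading form of $z_1$ is $y^\rho$. The forms $y^\rho,z_2,\dots,z_n$ are algebraically independent, so for any nonzero germ $f$ at $o_j$ we have
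$$\mult_{p_j}\pi^*f=\min\{\rho u_1+u_2+\dots+u_n:\ z^u\text{ appears in }f\}=w\ord_bf.$$

Let $L=\pi^*{\sh O}_\pp(a)$. Then $L^n=a^{n-1}\rho=r(aw)^n$. Suppose that a nonzero section $s$ of $kL$ has multiplicity greater than $kaw$ at every $p_j$. Its norm is a nonzero form $f$ of degree $\rho ka$, and $\pi^*f$ is the product of the $\rho$ conjugates of $s$ under the covering group. This group fixes each $p_j$, so $\mult_{p_j}\pi^*f>\rho kaw$. Thus $\ord_bf>\rho ka$ at every $o_j$, contradicting (\ref{bound}). Lemma \ref{criterion} now gives $\eps(L;p_1,\dots,p_r)=aw$, as required.
\end{proof}

\section{Proof of the main results}

\subsection{Singular covers as fibers}

A cover of type $m>1$ is singular at the points $p_j$, but only with hypersurface singularities. This allows us to transfer its Seshadri constant to a smooth variety at the cost of a single dimension.

\begin{prop}\label{fiber}
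Let $V$ be a cover of dimension $k$ with the three properties listed in Lemma \ref{existence}, and let $w=\eps({\sh O}_V(1);p_1,\dots,p_r)$. For every $n>k$, there exist a smooth projective $n$-fold $X\supset V$ and an ample line bundle $L$ on $X$ such that $\eps(L;p_1,\dots,p_r)=w$.
\end{prop}

\begin{proof}
Let $D=Nc\geq2$. Introduce a new variable $t$ of weight $1$, and for general $\lambda\in\cc$ consider
$$V^+=\{y^N=F+tx_0^{D-1}+\lambda t^D\}\subset\pp(1,1,a_1,\dots,a_k,c).$$
Its section by $t=0$ is $V$. A point with nontrivial stabilizer has $t=0$, so $\cc^*$ acts freely on the punctured cone over $V^+$, and ${\sh O}_{V^+}(1)$ is an ample line bundle.

We claim that $V^+$ is smooth. In the chart $t=1$, it is a general fiber of a polynomial function on affine space. At a smooth point of the Cartier divisor $V$, it is smooth as well. At the remaining points, which are among the $p_j$, we have $t=0$ and $x_0\neq0$, so the derivative of the equation with respect to $t$ does not vanish. This proves the claim. Moreover, $V^+$ is connected, being an ample divisor of positive dimension.

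The base scheme $\{t=x_0=0\}$ of the pencil spanned by $t$ and $x_0$ is smooth of codimension two in $V^+$. Its blowup is therefore a smooth subvariety $X_1\subset V^+\times\pp^1$ of dimension $k+1$, and $V$ is a fiber of $X_1\to\pp^1$. Let
$$X=X_1\times\pp^{n-k-1},\qquad f:X\longrightarrow\pp^1\times\pp^{n-k-1},$$
and identify $V$ with the fiber of $f$ over a suitable point $o$. Choose an integer $e\geq w$. The line bundle
$$L={\sh O}_{V^+}(1)|_X\otimes f^*{\sh O}(e,e)$$
is ample, since it is restricted from an ample line bundle on $V^+\times\pp^1\times\pp^{n-k-1}$.

We have $L|_V={\sh O}_V(1)$, so the infimum in (\ref{definition}) over the curves contained in $V$ is $w$. Let $C\not\subset V$ be an integral curve through some $p_j$. Then $f(C)$ is a curve, and some divisor in $|{\sh O}(1,1)|$ passes through $o$ without containing $f(C)$. Its pullback contains all the $p_j$ and does not contain $C$. Hence
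$$(L\cdot C)\geq e\sum_j\mult_{p_j}C\geq w\sum_j\mult_{p_j}C,$$
and such curves do not lower the infimum.
\end{proof}

\subsection{Proof of Theorem \ref{main theorem}}

By (\ref{CP}), one of (a) and (b) must hold. We prove that each of them is sufficient.

(a) Let $r\eps^n=d$. Choose pairwise coprime integers $a_1,\dots,a_n\geq\max\{2,3/\eps\}$, and take $\rho=da$ and $m=1$. Then (\ref{standing}) holds with $w=\eps$, and $a$ divides $N=\rho$. By Lemma \ref{existence}, there is a smooth cover $X$ of type $1$ on which $L={\sh O}_X(1)$ is an ample line bundle. By Proposition \ref{value}, $\eps(L;p_1,\dots,p_r)=\eps$.

(b) Let $\eps^k=d/m$, where $d$ and $m$ are positive integers and $k<n$. We apply \S\ref{covers} in dimension $k$. Choose pairwise coprime integers $a_1,\dots,a_k\geq\max\{2,3/\eps\}$ with $m\mid a_1$, and let $\rho=rda/m$, which is an integer. Then (\ref{standing}) holds with $w=\eps$, and $a$ divides $N=\rho m=rda$. Let $V$ be a cover of type $m$ with the three properties of Lemma \ref{existence}. Proposition \ref{value} gives $\eps({\sh O}_V(1);p_1,\dots,p_r)=\eps$, and Proposition \ref{fiber} produces the required $n$-fold. \qed

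\begin{rmk}
Here are two small cases with $r=1$. The value $\sqrt2$ is attained on smooth surfaces $y^{24}=F$ in $\pp(1,3,4,c)$. For $1/\sqrt2$, we may take $(a_1,a_2)=(6,5)$, $\rho=15$ and $m=2$. The surface $y^{30}=F$ in $\pp(1,6,5,c)$ then has degree $1$ and a double point, and it computes the Seshadri constant of the threefold in which it is a fiber. By (\ref{CP}), the value $1/\sqrt2$ does not occur at a point of a smooth surface.
\end{rmk}

\subsection{Proof of Theorem \ref{all r}}

Let ${\sh U}$ be the Zariski open set of forms $F$ of degree $Nc$ for which the punctured cone $y^N=F$ is smooth and acted on freely by $\cc^*$. The hypersurfaces $X_F$, for $F\in{\sh U}$, form a smooth projective family with connected fibers, polarized by line bundles of degree $d$.

Let first $r<3^n$, and $w=(d/r)^{1/n}$. Then $w>1/3$, so (\ref{standing}) holds with $\rho=N$, because $a_i\geq9$. We take $c$ large enough for Lemma \ref{existence} to apply, with $m=1$, to each of these finitely many values of $r$. By Proposition \ref{value}, for each of them there are a form $F\in{\sh U}$ and $r$ points of $X_F$ at which the Seshadri constant is $w$.

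Consider the irreducible variety of pairs consisting of a form $F\in{\sh U}$ and $r$ distinct points of $X_F$. For each rational $0<t<w$, the pairs for which $L-tE$ is ample form a Zariski open subset, and we have just seen that it is nonempty. For very general $F$, all of these countably many open sets meet the fiber over $F$. Thus the theorem holds for $r<3^n$.

Fix such an $F$, let $X=X_F$ and $e=d^{1/n}$, and choose $p\in X$ with $\eps(L;p)=e$. For the remaining values of $r$ we bring the points close to $p$, in the spirit of \cite{RR09}. If a nonzero section of $kL$ has multiplicity $\mu$ at $p$, then, since $L-eE$ is nef on the blowup of $p$,
$$0\leq\big((kL-\mu E)\cdot(L-eE)^{n-1}\big)=e^{n-1}(ke-\mu).$$
After trivializing $L$ near $p$, this says that the system $(\mathrm H^0(X,kL))_{k\geq1}$ admits $(e,\dots,e)$.

Let $r\geq3^n$ and $w=(d/r)^{1/n}$. By Corollary \ref{flexible}(b) and transitivity, the same system admits $((w,\dots,w),r)$. In other words, there are $r$ points of $X$ which satisfy the hypothesis of Lemma \ref{criterion}. The Seshadri constant at these points is $w$, and by the openness of ampleness the same is true at $r$ very general points. \qed

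\end{document}
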